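\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}

\title[Vanishing theorems for completed cohomology]
{Vanishing theorems for the completed cohomology of Harris--Taylor Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\fm{\mathfrak m}
\newcommand\fp{\mathfrak p}
\newcommand\bA{\mathbb A}
\newcommand\bH{\mathbb H}
\newcommand\bT{\mathbb T}
\newcommand\bF{\mathbf F}
\newcommand\bQ{\mathbf Q}
\newcommand\bZ{\mathbf Z}
\newcommand\bx{\mathbf x}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
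\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\sA{\mathsf A}
\newcommand\sN{\mathsf N}
\newcommand\sU{\mathsf U}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pb}{pb}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\begin{abstract}
We bound the degrees in which an arbitrary prime ideal of the big $p$-adic Hecke algebra occurs in the cohomology of a Harris--Taylor Shimura variety. The bound is given by the longest string of consecutive Tate twists in the associated Galois representation, and it cannot be improved in any degree. In particular, completed cohomology is concentrated in the middle degree at every irreducible Galois representation, whatever its reduction and its weights. The annihilators we obtain are uniform in the level and the coefficients.
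\end{abstract}

\maketitle

\section{Introduction}

Let $X_K$ be one of the Shimura varieties studied by Harris and Taylor \cite{HT}. It is defined over a CM field $F=F^+\cK$, with $\cK$ imaginary quadratic, and its group $G$ comes from a division algebra of dimension $n^2\geq 4$ over $F$. It is projective of dimension $d\coloneqq n-1$. Let $p$ be a prime. A mod $p$ Hecke eigensystem $\fm$ in the cohomology of $X_K$ has an $n$-dimensional semisimple representation $\rho_\fm$ of $\Gamma_F\coloneqq\Gal(\ov F/F)$ attached to it, and the following is known.

\begin{thm}\label{known}
Suppose that $\rho_\fm$ is irreducible and $H^j(X_K,\ov\bF_p)_\fm\neq0$.
\begin{enumerate}
\item \textup{(Koshikawa \cite{Ko})} One has $n/2\leq j\leq 2d-n/2$.
\item \textup{(Boyer \cite{Bo2})} If $[F(\zeta_p):F]>n$, then $j=d$.
\end{enumerate}
\end{thm}

One also has $j=d$ if some Frobenius element is generic for $\rho_\fm$ \cite{Bo1,CS}; see \cite{KS} for the ranges expected under other local conditions. These are all conditions on a residual representation. No such condition can apply to a $p$-adic representation whose reduction is $\ov\bF_p\oplus\ov\bF_p(-1)\oplus\dots\oplus\ov\bF_p(1-n)$, because this eigensystem occurs in $H^0$. Our aim is to replace $\fm$ by an \emph{arbitrary prime ideal} of the big Hecke algebra, and to find the optimal range.

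Let $K=K^pK_p$, and fix a finite set $S$ of primes containing $p$ and the bad primes. Let $M$ run over the finite smooth $\bZ_p[K_S]$-modules, viewed as local systems, and let $\bT$ be the closure of the Hecke algebra in $\prod_M\End H^*(X_K,M)$. By Shapiro's lemma, $\bT$ acts on the completed cohomology
\[
\wt H^j\coloneqq\varprojlim_m\varinjlim_{K'_p}H^j(X_{K^pK'_p},\bZ/p^m).
\]
Each prime ideal $\fp\subset\bT$ has a semisimple representation $\rho_\fp$ of $\Gamma_F$ over an algebraic closure of its residue field (\S\ref{det}).

Put $\Gamma=\Gamma_F$ if $p$ is odd, and $\Gamma=\Gamma_{F(\sqrt{-1})}$ if $p=2$. Let $\rho$ be a semisimple representation of the abstract group $\Gamma$ over an algebraically closed field that is a $\bZ_p$-algebra. We write $s(\rho)$ for the largest $s$ such that $\rho$ contains a \emph{string}
\[
\sigma\oplus\sigma(-1)\oplus\dots\oplus\sigma(1-s),\qquad\sigma\neq0.
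\]
Here is our main result.

\begin{thm}\label{main}
Let $\fp$ be any prime ideal of $\bT$. There is an element of $\bT\smallsetminus\fp$ that annihilates $H^j(X_K,M)$ for all $M$ and all $j$ with $|j-d|\geq s(\rho_\fp)$. Hence $\wt H^j_\fp=0$ for these $j$. If $\rho_\fp$ is irreducible, this applies to every $j\neq d$.
\end{thm}

We deduce it from an integral statement in which the ramification set varies as well. The coefficients of the characteristic polynomial of $\gamma\in\Gamma$ can be regarded as Hecke operators on $H^*(X_K,M)$, well defined modulo an ideal $I$ with $I^{2n}=0$.

\begin{thm}\label{uniform}
Let $f$ be a polynomial over $\bZ_p$ in the coefficients of the characteristic polynomials of finitely many elements of $\Gamma$. Suppose that $f(\rho)=0$ for every $n$-dimensional $\rho$ with $s(\rho)>|j-d|$. Then there is an integer $N$ such that $f^N$ annihilates $H^j(X_K,M)$ for all $K$, $S$ and $M$.
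\end{thm}

\begin{cor}\label{exponent}
Let $\cO$ be the ring of integers of a finite extension of $\bQ_p$, and let $\rho\colon\Gamma_F\to\GL_n(\cO)$ be continuous, unramified almost everywhere, and irreducible over $\ov\bQ_p$. A single power of $p$ kills every Hecke eigenclass with the eigenvalues of $\rho$ in $H^j(X_K,M)$, for all $j\neq d$, all $K$, and all finite smooth $\cO[K]$-modules $M$.
\end{cor}

The string can be read off from the Galois action, normalized as in \S\ref{setting}. This is a global form, at every point of $\Spec\bT$, of the consequence of the Arthur--Kottwitz conjecture discussed in the introduction of \cite{Ko}.

\begin{thm}\label{galois}
Let $\bT\to L$ be a homomorphism to an algebraically closed field, with kernel $\fp$. Let $W$ be a finite-dimensional irreducible subquotient of the $(\bT\otimes L)[\Gamma]$-module $\wt H^j\otimes L$, or of $H^j(X_K,M)\otimes L$, on which $\bT$ acts through this homomorphism. Then $\rho_\fp|_\Gamma$ contains $\bigoplus_kW(k)$, where $k$ runs over the integers from $0$ to $j-d$ inclusive.
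\end{thm}

Finally, the range in Theorem \ref{main} is optimal in each degree $j\le d$, and hence, by Poincar\'e duality, in each degree.

\begin{thm}\label{sharp}
Let $1\leq s\leq n$. There is a Harris--Taylor datum of rank $n$ such that, for infinitely many $p$, there exist $K$ and $\fm$ with $s(\rho_\fm)=s$ and $H^{n-s}(X_K,\ov\bF_p)_\fm\neq0$.
\end{thm}

\begin{rem}
Two recent results also go beyond residual conditions. Lan and Pan \cite{LP} prove vanishing for rational completed cohomology at sufficiently regular infinitesimal characters. For quasi-split unitary groups, \cite{AHTW} gives a quantitative form of generic vanishing at one auxiliary prime. Theorem \ref{main} needs neither regular weights nor a generic element in the image of $\rho_\fp$. On the other hand, we treat only the Harris--Taylor signature, we do not compute $N$, and for $p=2$ our strings are strings over $F(\sqrt{-1})$.
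\end{rem}

The proof starts from a uniform version of Boyer's theorem on Frobenius eigenvalues. As in \cite{Ko}, the Chebotarev theorem turns it into a condition on each element of $\Gamma$. Such conditions are too weak by themselves: every element of $\PGL_3$ has a repeated eigenvalue in the adjoint representation. The main step, Proposition \ref{substitute}, shows that in any identity valid at all levels, a group element may be replaced by a \emph{spectral projector}. The projector is realized by inertia at a Taylor--Wiles place, and further such places are used to cancel the obstructions to deforming cohomology classes.

We use the parahoric Taylor--Wiles places of Thorne \cite{Th1,MT}. Ultrafilters were brought into patching by Scholze \cite{Sch2}, and the idea of working up to bounded powers of a resultant comes from \cite{Pan,NT}. Cancelling the contributions of several auxiliary places is reminiscent of the method of \cite{KLR} for Galois deformations.

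\section{Preliminaries}

\subsection{Setting}\label{setting}
The Shimura datum is that of \cite[I.7]{HT}, and $X_K$ is the moduli space of \cite[III.1]{HT}. Cohomology is \'etale cohomology over $\ov F$, Frobenius elements are geometric, and $\epsilon$ is the $p$-adic cyclotomic character. If $\ell=uu^c$ splits in $\cK$, then $G(\bQ_\ell)$ is the product of a similitude factor $\bQ_\ell^\times$ and of inner forms of $\GL_n(F_v)$ for $v\mid u$.

A \emph{triple} $x=(K,S,M)$ consists of a neat level $K$, a finite smooth $\bZ_p[K]$-module $M$, and a finite set of primes $S\ni p$. We require that outside $S$ the datum is unramified, and $K$ is hyperspecial and acts trivially on $M$. A place $v$ of $F$ is \emph{good} if it has degree one over a prime $q_v\notin S$. For such $v$, put
\[
P_v(X)=\sum_{b=0}^n(-1)^bq_v^{b(b-1)/2}T_{v,b}X^{n-b},
\]
where $T_{v,b}$ is the double coset of $\diag(q_v^{-1}1_b,1_{n-b})\in\GL_n(F_v)$. We write $H^j(x)=H^j(X_K,M)$, and $\bT(x)\subset\End H^*(x)$ for the finite ring generated by the $T_{v,b}$. Thus $\bT=\varprojlim_M\bT(K,S,M)$, the modules $M$ being ordered by inclusion as direct summands.

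The central subgroup $\bA_{\cK,f}^\times$ acts on $H^*(x)$ through $\bA_{\cK,f}^\times/\cK^\times$. By class field theory, there is a character of $\Gamma_\cK$ with values in these operators that sends $\Frob_u$ to the element $\ell$ of the similitude factor. We always twist the action of $\Gamma_F$ by this character. These are the normalizations of \cite{Ko}, where the twist is called $\chi_\fm$.

\subsection{The congruence relation}
Fix $0\leq j\leq2d$ until the end of \S\ref{proofs}, and put $s=|j-d|+1$. Put $\kappa=\epsilon^{-1}$ if $j\leq d$, and $\kappa=\epsilon$ otherwise. For a monic polynomial $P$ over a commutative ring and elements $c,\Phi$ of that ring, let $J(P,c,\Phi)$ be the ideal generated by the coefficients of the remainder of $P$ upon division by
\[
(X-\Phi)(X-c\Phi)\cdots(X-c^{s-1}\Phi).
\]
Note that it contains $P(\Phi)$. The next result combines Boyer's use of the Newton strata \cite{Bo1} with the computation behind the congruence relation \cite{We}.

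\begin{prop}\label{congruence}
For every triple $x$ and every good place $v$, the $n$-th power of $J(P_v,\kappa(\Frob_v),\Frob_v)$ annihilates $H^j(x)$.
\end{prop}

\begin{proof}
Put $q=q_v$, and suppose first that $j\leq d$. By \cite[III.4]{HT}, $X_K$ has a smooth projective model over $\cO_{F_v}$, to which $M$ extends. It carries a one-dimensional $q$-divisible group $\cG$ of height $n$. Let $Y$ be the geometric special fiber, and $Y^h\subset Y$, for $1\leq h\leq n$, the locus where the connected part of $\cG$ has height $h$. It is smooth of dimension $n-h$, and affine by a theorem of Ito; see \cite[\S1]{Bo1}. Hence $H^j_c(Y^h,M)=0$ for $h<n-j=s$.

The correspondence $T_{v,b}$ divides $\cG$ by its subgroups of order $q^b$. It extends to a normal scheme finite over both copies of the integral model, namely a quotient of a model with Drinfeld level structure. It acts by pullback and trace. The trace weights a point above $y\in Y$ by the number of points specializing to it above a fixed characteristic zero lift of $y$. The strata are stable under isogeny, so this action is compatible with the excision sequences. It therefore suffices to show that $J$ annihilates $H^*_c(Y^h,M)$ for $h\geq s$.

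A cohomological correspondence with support finite over both factors is a map of sheaves, and is determined by its stalks. So we may compute with zero-cycles, on a cover of level prime to $q$ that trivializes $M$. The twisted action of $\Frob_v$ comes from the map $\Phi$ that divides $\cG$ by the kernel of its Frobenius, with similitude factor $1$. Let $T'_c$ be the correspondence on $Y^h$ that divides $\cG$ by its \'etale subgroups of order $q^c$. At a lift of a point of $Y^h$, the connected part of $\cG[q]$ is a subspace $\bF_q^h\subset\bF_q^n$. There are $\binom hi_qq^{(h-i)c}$ subspaces that meet $\bF_q^h$ in dimension $i$ and have a given $c$-dimensional image in the quotient. Thus
\[
T_{v,b}=\sum_{i+c=b}\binom hi_qq^{(h-i)c}\,\Phi^iT'_c
\]
on $Y^h$. By the $q$-binomial theorem,
\[
P_v(X)=\prod_{k=0}^{h-1}(X-q^k\Phi)\cdot\sum_{c=0}^{n-h}(-1)^cq^{c(c-1)/2+hc}\,T'_cX^{n-h-c},
\]
as required.

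For $j>d$, apply this to $H^{2d-j}(X_K,\Hom(M,\bQ_p/\bZ_p))$ and use Poincar\'e duality. The transpose of $\Frob_v$ is $q^d\Frob_v^{-1}$, and that of $P_v(X)$ is $P_v(0)^{-1}X^nP_v(q^d/X)$. So the ratio $q$ is replaced by $q^{-1}$.
\end{proof}

\subsection{Parahoric level}\label{parahoric}
Fix $0<a<n$. Let $\cH\subset\cH_a$ be the invariants of $S_n$ and of $S_a\times S_{n-a}$ in $\bZ_p[\theta_1,\dots,\theta_n]$. Then $\cH_a$ is finite free over $\cH$, and classifies the factorizations of the universal monic polynomial as $AB$, where
\[
A=\prod_{b\leq a}(X-\theta_b),\qquad B=\prod_{b>a}(X-\theta_b).
\]
Put $\Res=\prod_{b\leq a<b'}(\theta_b-\theta_{b'})$ and $\cH'=\cH_a[1/\Res]$.

Let $v$ be good with $q_v\equiv1\bmod 4p$, and take $q_v^{1/2}\in1+2p\bZ_p$. Let $\Delta_v$ be the maximal $p$-quotient of $\bF_{q_v}^\times$, and fix a generator of it. Let $U_0\subset\GL_n(\cO_{F_v})$ be the standard parahoric subgroup of type $(a,n-a)$. The determinant of the first block gives a map $U_0\to\Delta_v$, with kernel $U_1$.

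For $U=U_0$ or $U_1$, the Hecke algebra over $\bZ_p$ of the Levi subgroup $\GL_a\times\GL_{n-a}$, at the level cut out by $U$, maps to the Hecke algebra of $(\GL_n(F_v),U)$. For an admissible $\pi$ in characteristic zero, $\pi^U$ is then isomorphic, as a module, to the corresponding invariants of the normalized Jacquet module. See \cite[II.6, II.10]{Vi} and \cite[\S3]{MT}. What is needed there is the invertibility of the double coset of $z=\diag(q_v1_a,1_{n-a})$. This holds because the double coset of $z$ in the pro-$q_v$ Iwahori--Hecke algebra is invertible and commutes with the characteristic function of $U$.

The Hecke polynomials of the two blocks give monic polynomials $A_v,B_v$, whose coefficients commute with each other and with $\Delta_v$. We normalize them so that, at level $U_0$, they are $A$ and $B$, with $\theta_b$ equal to $q_v^{d/2}$ times the Bernstein element for $q_v^{-1}$ in the $b$-th entry. In particular $A_vB_v=P_v$ on spherical vectors. We let $\Delta_v$ act at level $U_1$ by the inverse diamond operators. Let $\omega_v\colon W_{F_v}\to F_v^\times/q_v^{\bZ}\to\Delta_v$ come from class field theory, and set
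\[
r_v=(r_{A_v}\otimes\omega_v)\oplus r_{B_v},
\]
where $r_{A_v},r_{B_v}$ are unramified and send $\Frob_v$ to the companion matrices. For $\sigma\in W_{F_v}$, the coefficients of $\det(X-r_v(\sigma))$ come from the Bernstein center of $\GL_n(F_v)$, by the description of $\pi^{U_1}$ above. If $\pi$ is irreducible, they act on $\pi^{U_1}$ by scalars, and give the characteristic polynomial of $\sigma$ on the Langlands parameter of $\pi^\vee\otimes|\det|^{-d/2}$.

For a finite set $Q$ of such places with distinct residue characteristics, let $K(Q)\subset K$ have the factor $U_0$ at each $v\in Q$. Suppose that $\Delta_Q=\prod\Delta_v$ acts on $M$, commuting with $K$, and let $K(Q)$ act through $K\times\Delta_Q$. As $A_v,B_v$ commute with $\Delta_Q$, they act on $H^*(X_{K(Q)},M)$, compatibly with long exact sequences and with the Hochschild--Serre spectral sequence from level $U_1$. The inverse diamond operators act there as $\Delta_Q$ acts on $M$.

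\begin{lem}\label{old}
If $\Delta_v$ acts trivially on $M$ and $q_v^{1/2}-1$ kills $M$, then $\Res$ kills the kernel and the cokernel of the map induced by pullback
\[
H^*(X_K,M)\otimes_\cH\cH_a\longrightarrow H^*(X_{K(v)},M).
\]
\end{lem}

\begin{proof}
Write $\prod_{b\leq a<b'}(\theta_b\otimes1-1\otimes\theta_{b'})=\sum_ih_i\otimes h'_i$ with $h_i,h'_i\in\cH_a$. For $\sigma\in S_n$, the sum $\sum h_i\sigma(h'_i)$ equals $\Res$ if $\sigma\in S_a\times S_{n-a}$, and is zero otherwise. Let $\Tr\colon\cH_a\to\cH$ be the trace. For a module over $\bZ_p[\bZ^n\rtimes S_n]$, let $\pb$ and $\tr$ be the inclusion and the trace between its invariants under $S_n$ and under $S_a\times S_{n-a}$. For $h\in\cH_a$, we get
\[
\sum_ih_i\circ\pb\circ\tr\circ h'_i=\Res,\qquad\tr\circ h\circ\pb=\Tr(h),\qquad\sum_ih_i\Tr(h'_ih)=\Res\cdot h.
\]
The structure constants for composing double cosets between parahoric levels are polynomials in $q_v$, which specialize at $1$ to those of $\bZ^n\rtimes S_n$. Hence the same identities hold for pullback and trace on our cohomology groups. They say that $c\mapsto\sum\tr(h'_ic)\otimes h_i$ is inverse to the given map up to the factor $\Res$.
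\end{proof}

\subsection{Galois determinants}\label{det}
We use determinants in the sense of \cite{Ch}. A determinant on a monoid algebra is determined by the characteristic polynomials of the elements of the monoid, and is defined over the ring generated by their coefficients. Over an algebraically closed field it comes from a unique semisimple representation. We write $P_\gamma(X)=D(X-\gamma)$.

\begin{prop}\label{determinant}
Let $Q$ and $M$ be as in \S\ref{parahoric}, with $Q$ possibly empty. Let $\bT_Q\subset\End H^*(X_{K(Q)},M)$ be generated by $\Delta_Q$, the coefficients of $A_v,B_v$ for $v\in Q$, and the $T_{w,b}$ for the good places $w$ of other residue characteristics. There are an ideal $I_Q$ with $I_Q^{2n}=0$ and a continuous $n$-dimensional determinant of $\Gamma_F$ over $\bT_Q/I_Q$ such that $P_{\Frob_w}=P_w$ for these $w$, and $P_\sigma=\det(X-r_v(\sigma))$ for $v\in Q$ and $\sigma\in W_{F_v}$.
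\end{prop}

\begin{proof}
Choose a small tame level $K'^p$, normal in $K(Q)$ and acting trivially on $M$, which is $U_1$ at $Q$ and unchanged at the places $w$. Let $\bT^\sharp$ be the subalgebra of the abstract Hecke algebra of $K'^p$ generated by the $T_{w,b}$, by $\Delta_Q$, and by the coefficients of all $\det(X-r_v(\sigma))$.

Let $\omega$ be the Hodge line bundle. By \cite[Theorem IV.3.1]{Sch}, the Hecke action on $\varinjlim_{K'_p}H^*(X_{K'^pK'_p},\bZ/p^m)$ factors through the action on a finite sum of spaces $H^0(X_{K'^pK'_p},\omega^k)$, with $k$ as large as we like. (The theorem is stated for subgroups of symplectic groups. It applies because $X_{K'^pK'_p}$ is a finite union of quotients for the unitary group, and all our operators belong to that group.)

These spaces decompose into cohomological automorphic representations $\pi$ of $G$. Each $\pi$ has a base change to the discrete spectrum of $\GL_n$ over $F$, compatible at the places in question \cite[VI.1.1, VI.2.1]{HT}. By the classification of the discrete spectrum and \cite[Theorem 3.2.3]{CH}, it has a Galois representation that matches $\pi_w^\vee\otimes|\det|^{-d/2}$ up to semisimplification at all these places, including those in $Q$.

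The algebra $\bT^\sharp$ acts on each $\pi$ by scalars. Its image $\bT^\sharp/\mathfrak a$ on the finite sum is therefore reduced and finite over $\bZ_p$, and by the Chebotarev theorem it carries a determinant with the required properties. Take the sum large enough for all cyclic summands $\bZ/p^m$ of $M$. The Hochschild--Serre spectral sequence for $K(Q)/K'^p$ shows that $\mathfrak a^{2d+1}$ kills $H^*(X_{K(Q)},M)$. Put $I_Q=\mathfrak a\bT_Q$.
\end{proof}

For a triple $x$, consider the ideals of $\bT(x)$ modulo which there is a continuous determinant with $P_{\Frob_w}=P_w$ for all good $w$. By the Chebotarev theorem, they are stable under intersection. So there is a smallest one, $I(x)$, and $I(x)^{2n}=0$. These ideals and determinants are compatible as $M$ grows. In the limit we get a determinant over a quotient of $\bT$ by a nilpotent ideal, and this defines $\rho_\fp$.

Let $\cA(x)\subset\End H^j(x)$ be the algebra generated by $\bT(x)$ and $\Gamma_F$, and put $\ov\cA(x)=\cA(x)/I(x)\cA(x)$. Proposition \ref{congruence} and the Chebotarev theorem give
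\begin{equation}\label{basic}
J(P_\gamma,\kappa(\gamma),\gamma)^n=0\quad\text{in }\ov\cA(x),\qquad\text{for all }\gamma\in\Gamma_F.
\end{equation}

\section{Proof of Theorems \ref{main}, \ref{uniform} and \ref{galois}}\label{proofs}

\subsection{Families}
Fix $0<a<n$. A \emph{family} $\bx$ consists of a set of indices with a filter and, for each index $\iota$, a triple $x_\iota=(K_\iota,S_\iota,M_\iota)$ and a nonprincipal ultrafilter $\cV_\iota$ on the set of degree one places, along which $q_v\to1$ in $\bZ_p$. In this subsection and the next, $M_\iota$ may be a bounded complex of finite modules; \S\ref{parahoric} applies to complexes without change. Put
\[
H^*(\bx)=\sideset{}{'}\prod_\iota H^*(x_\iota).
\]
Here $\prod'$ is the product modulo the elements that vanish for almost all indices. It is an exact functor. Since $H^*(x_\iota)$ is finite, the action of $P_v$ on it is the same for $\cV_\iota$-almost all $v$. This makes $H^*(\bx)$ an $\cH$-module, and we put
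\[
H'^{\,*}=H^*(\bx)\otimes_\cH\cH'.
\]

Let $\Lambda$ be a $\bZ_p[y_1,\dots,y_r]$-module, finite free over $\bZ_p$, on which the $y_b$ are nilpotent. We define a family $\bx(\Lambda)$ indexed by pairs $(\iota,Q)$, where $Q=(v_1,\dots,v_r)$. ``Almost all'' now means: for almost all $\iota$, for $\cV_\iota$-almost all $v_1$, \dots, for $\cV_\iota$-almost all $v_r$, in this order. The level at $(\iota,Q)$ is $K_\iota(Q)$. The coefficients are $M_\iota\otimes\Lambda$, where the generator of $\Delta_{v_b}$ acts by $1+y_b$; this makes sense for almost all indices. The ultrafilter is again $\cV_\iota$. Put
\[
\delta=\prod_{b,b'}\Res(A_{v_b},B_{v_{b'}})\in\cH_a^{\otimes r},\qquad\bH^*(\Lambda)=H^*(\bx(\Lambda))[1/\delta].
\]
Short exact sequences of modules $\Lambda$ give long exact sequences.

\begin{lem}\label{independent}
For every $r\geq1$, pullback identifies $\bH^*(\bZ_p)$ with $H'^{\,*}$. More generally, inserting new variables that act on $\Lambda$ by zero, at any positions, does not change $\bH^*(\Lambda)$.
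\end{lem}

\begin{proof}
A finite group equals its ultrapowers. So Lemma \ref{old} gives
\[
\bH^*(\bZ_p)=H^*(\bx)\otimes_\cH(\cH_a\otimes_\cH\dots\otimes_\cH\cH_a)[1/\delta].
\]
If $AB=A'B'$ are two factorizations of type $(a,n-a)$ and $A$ is coprime to $B'$, then $A=A'$. Hence the ring on the right is $\cH'$.

Forgetting some of the places respects the filters. Pullback therefore gives a map, compatible with long exact sequences, from the old $\bH^*(\Lambda)$ to the new one. It is the identity of $H'^{\,*}$ for $\Lambda=\bZ_p$, and every $\Lambda$ is a successive extension of copies of $\bZ_p$.
\end{proof}

\subsection{Cancelling the obstructions}
For $\zeta\in\bZ_p^r$, let $\Lambda_k=\Lambda_k(\zeta)$ be $\bZ_p[y]/(y^k)$, with $y_b$ acting by $\zeta_by$. Note that if $\bH^*(\Lambda_k)\to H'^{\,*}$ is surjective, then so is $\bH^*(\Lambda_k)\to\bH^*(\Lambda_i)$ for every $i\leq k$. Indeed, after subtracting a lift of its reduction, a class comes from $\bH^*(\Lambda_{i-1})$ by multiplication by $y$, and we use induction on $i$.

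\begin{prop}\label{lift}
For every $k\geq1$ there are $r$ and $\zeta\in\bZ_p^r$, with $\zeta_1=1$, such that $\bH^*(\Lambda_k(\zeta))\to H'^{\,*}$ is surjective for every family.
\end{prop}

\begin{proof}
The case $k=1$ is trivial. Suppose that $\zeta$ works for $k$, and fix a family $\bx$. Consider the connecting map $\bH^*(\Lambda_k)\to H'^{\,*+1}$ of
\[
0\to\bZ_py^k\to\Lambda_{k+1}\to\Lambda_k\to0.
\]
It vanishes on the image of $y\colon\bH^*(\Lambda_{k-1})\to\bH^*(\Lambda_k)$, by the preceding observation. So it factors through a map $o\colon H'^{\,*}\to H'^{\,*+1}$.

Choose $u_1=1,u_2,\dots,u_m\in\bZ_p$ with $\sum u_i^k=0$. This is possible since $1-p^e$ is a $k$-th power for large $e$. We use $m$ consecutive blocks of $r$ places, and let the variables of the $i$-th block act by $\zeta z_i$ on
\[
\Lambda=\bZ_p[z_1,\dots,z_m]/\mathfrak b,\qquad\Lambda^+=\bZ_p[z_1,\dots,z_m]/(z_1,\dots,z_m)\mathfrak b,
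\]
where $\mathfrak b=(z_1^k,\dots,z_m^k)$. Thus $\Lambda=\Lambda_k^{\otimes m}$. Apply the induction hypothesis to the family $\bx(\Lambda_k^{\otimes(i-1)})$, localize, and use Lemma \ref{independent}. This shows that $\bH^*(\Lambda_k^{\otimes i})\to\bH^*(\Lambda_k^{\otimes(i-1)})$ is surjective. So any $c\in H'^{\,*}$ has a lift $\tilde c\in\bH^*(\Lambda)$.

The kernel of $\Lambda^+\to\Lambda$ is $\bigoplus_i\bZ_pz_i^k$. To compute the $i$-th component of the obstruction to lifting $\tilde c$ to $\Lambda^+$, set the other variables equal to zero. By Lemma \ref{independent}, this component is $o(c)$, \emph{independently of $i$}. Now substitute $z_i=u_iy$. The obstruction to lifting the image of $\tilde c$ modulo $y^{k+1}$ is $\sum u_i^k\,o(c)=0$. Hence $(u_1\zeta,\dots,u_m\zeta)$ works for $k+1$.
\end{proof}

\begin{cor}\label{torsion}
Let $\Pi\in\bZ_p[y]$ be nonzero modulo $p$. Let $k$ be large enough in terms of $\Pi$, and take $\zeta$ as in Proposition \ref{lift}. If two $\bZ_p[y]$-linear endomorphisms $c,c'$ of $\bH^j(\Lambda_k)$ are killed by $\Pi$, then $cc'$ induces zero on $H'^j$.
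\end{cor}

\begin{proof}
By the long exact sequence, $y^{k-1}$ factors as
\[
\bH^j(\Lambda_k)\twoheadrightarrow H'^j\hookrightarrow\bH^j(\Lambda_k).
\]
In particular $c$ and $c'$ act on $H'^j$. The same factorization holds for the family with coefficients $[M_\iota\xrightarrow{p^e}M_\iota]$ in degrees $-1$ and $0$, whose cohomology contains the previous one modulo $p^e$. So the second arrow remains injective modulo $p^e$.

Let $e$ be the valuation of the lowest nonzero coefficient of $\Pi$. For large $k$, we have $p^ey^{k-1}\in(\Pi)$ and $y^{k-1}\in(\Pi,p^e)$ in $\Lambda_k$. The first relation gives $p^ecH'^j=0$, and the second gives $c'H'^j\subset p^eH'^j$.
\end{proof}

\subsection{Identities}
Put $C=\kappa(\Gamma)\subset\bZ_p^\times$. This group is procyclic, by our choice of $\Gamma$. We call $\kappa(\gamma)$ the \emph{weight} of $\gamma$. Take countably infinitely many noncommuting variables of each weight $c\in C$. Let $\mathsf R$ be the $\bZ_p$-algebra representing $n$-dimensional determinants on the free algebra in these variables, and let $\sA$ be the free algebra over $\mathsf R$. An element of $\sA$ is a polynomial in the variables and in the coefficients of the characteristic polynomials of monomials. It can be evaluated at elements of any algebra equipped with an $n$-dimensional determinant.

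An \emph{evaluation} is a triple $x$ together with a weight-preserving map from the variables to $\Gamma$. It gives a homomorphism $\sA\to\ov\cA(x)$. Let $\sN\subset\sA$ be the intersection of the kernels of all evaluations. We call its elements \emph{identities}. They are stable under replacing variables by monomials of the same weight.

Let $\mathsf g$ be a variable of weight $1$, and make $\sA$ an $\cH$-algebra by means of $P_{\mathsf g}$. Let $e(X)\in\cH'[X]$ be a polynomial with $e\equiv1\bmod A^n$ and $e\equiv0\bmod B^n$.

\begin{prop}\label{substitute}
Let $f(\mathsf x_0,\mathsf x_1,\dots)$ be an identity not involving $\mathsf g$, where $\mathsf x_0$ has weight $1$. Then $f^\flat\coloneqq f(1-e(\mathsf g),\mathsf x_1,\dots)$ generates a nilpotent two-sided ideal of $(\sA/\sN)\otimes_\cH\cH'$.
\end{prop}

\begin{proof}
\emph{Step 1: the family.} Let $\iota$ run over all evaluations, with the trivial filter. Let $g_\iota\in\ker\kappa$ be the value of $\mathsf g$. By the Chebotarev theorem, we can choose $\cV_\iota$, decomposition groups, and Frobenius lifts $\phi_v\in\ker\omega_v$ such that $\phi_v\to g_\iota$ along $\cV_\iota$. Then $q_v\to1$, so we have a family $\bx$. Choose $\tau_v$ in the inertia group such that $\omega_v(\tau_v)$ is the fixed generator.

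Let $k$ be an integer, to be chosen in Step 4, and take $\zeta$ as in Proposition \ref{lift}. For an index $(\iota,Q)$ of $\bx(\Lambda_k)$, Proposition \ref{determinant} gives a ring $\bT_{\iota,Q}$, an ideal $I_{\iota,Q}$, and a determinant. Let $\cA_{\iota,Q}$ be the algebra generated by $\bT_{\iota,Q}$ and $\Gamma_F$ on $H^j$. Choose a finite quotient $\ov\Gamma$ of $\Gamma_F$ through which this action and the determinant factor, and put
\[
\cC_{\iota,Q}=(\bT_{\iota,Q}/I_{\iota,Q})[\ov\Gamma]\big/\bigl(P_\gamma(\gamma)^n:\gamma\in\ov\Gamma\bigr).
\]
The determinant descends to $\cC_{\iota,Q}$ by the Cayley--Hamilton theorem \cite[Lemma 1.21]{Ch}. By \eqref{basic}, this algebra maps to $\cA_{\iota,Q}/I_{\iota,Q}\cA_{\iota,Q}$. Apply $\prod'$ and invert $\delta$. We obtain an algebra $\wt\cA$ acting on $\bH^j(\Lambda_k)$, an ideal $\cI$ with $\cI^{2n}=0$, and an algebra $\cC$ with a determinant and a map $\cC\to\wt\cA/\cI$. Let $\phi,\tau\in\cC$ be given by $\phi_{v_1},\tau_{v_1}$, and let $\gamma_i\in\cC$ be given by the values of $\mathsf x_i$. We let $\cH'$ act through the place $v_1$, so that $P_\phi=AB$.

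\emph{Step 2: specialization.} Put $\cA'=(\prod_\iota\cA(x_\iota))\otimes_\cH\cH'$. It acts faithfully on $H'^j$. Indeed, faithfulness is clear before inverting $\Res$. Moreover, if each element of a product of finite modules is killed by a power of $\Res$, then a single power kills the product.

Every element of $\wt\cA$ acts on $H'^j$ as an element of $\cA'$. To see this, write its $(\iota,Q)$-component as a polynomial in the generators and set $y=0$. For fixed $\iota$, the result lies in the finite ring $\cA(x_\iota)\otimes_{\cH^{\otimes r}}\cH_a^{\otimes r}$, so it is constant for almost all $Q$. We get a homomorphism $\spe\colon\wt\cA\to\cA'$, which sends $(\phi_{v_1})$ to $(g_\iota)$. It is surjective, since each $\bT(x_\iota)$ is generated by operators at finitely many places.

Let $\cI'\subset\cA'$ be the nilpotent ideal generated by $\spe(\cI)$ and $\prod I(x_\iota)\cA(x_\iota)$. Modulo $\cI'$, the map $\spe$ respects the characteristic polynomials of monomials in $\phi$ and the $\gamma_i$. Indeed, at almost every index, both polynomials are represented by $P_w$ for one good place $w$ whose Frobenius class is close enough to the monomial. Therefore
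\[
c_{00}\coloneqq f(1-e(\phi),\gamma_1,\dots)\in\cC
\]
and $f^\flat$ have the same image in $\cA'/\cI'$. Now $\sA/\sN$ embeds in $\prod_\iota\ov\cA(x_\iota)$, and $\cH'$ is flat over $\cH$. So it suffices to show that the ideal of $\wt\cA$ generated by a lift of the image of $c_{00}$ acts nilpotently on $H'^j$.

\emph{Step 3: inertia.} Put $t=1+y$. If $\sigma$ lies in the inertia group at $v_1$, then $P_\sigma\equiv(X-1)^n\bmod y$, so $(\sigma-1)^{n^2k}=0$ in $\cC_{\iota,Q}$. Hence the image of inertia is a $p$-group, of exponent bounded in terms of $n$, $k$ and $\iota$. As $q_{v_1}\to1$, the tame relation shows that $\phi$ and $\tau$ commute in $\cC$.

The element $e=e(\phi)$ is an idempotent, since $A(\phi)^nB(\phi)^n=0$. For $m\in\bZ$, we have $P_{\phi\tau^m}(X)=t^{am}A(t^{-m}X)B(X)$, and so
\[
A\bigl(\phi(\tau/t)^m\bigr)^nB(\phi\tau^m)^n=0.
\]
The second factor is invertible on the part cut out by $e$, because $\tau-1$ is nilpotent. Thus $A(\phi(\tau/t)^m)^ne=0$ for all $m$. As $A^n$ is monic and $\phi$ is invertible, the Vandermonde determinant gives
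\[
e\prod_{0\leq i<i'\leq an}\bigl((\tau/t)^{i'}-(\tau/t)^i\bigr)=0.
\]
With $h=(n^2)!$, it follows that $((\tau/t)^h-1)^{n^4}e=0$. In the same way, $(\tau^h-1)^{n^4}(1-e)=0$. Consequently $\tau^h=(1-e+t^he)(1+\eta)$, where $\eta$ commutes with $e$ and $\eta^{n^4}=0$.

\emph{Step 4: interpolation.} For $m\geq0$, we have
\[
\tau^{hm}=(1-e+t^{hm}e)\sum_{i<n^4}\binom mi\eta^i.
\]
A determinant is a polynomial law. Expanding $f$, and writing integer-valued polynomials in terms of binomial coefficients, we get
\[
f(\tau^{hm},\gamma_1,\dots)=\sum_{\nu,\mu}c_{\nu\mu}\,t^{h\nu m}\binom m\mu,\qquad c_{\nu\mu}\in\cC.
\]
Here $c_{00}$ is the element of Step 2, and the finite range of $(\nu,\mu)$ depends only on $f$ and $n$. The left side vanishes in $\wt\cA/\cI$, because $f$ is an identity and $\tau_{v_1}$ has weight $1$.

The functions $m\mapsto t^{h\nu m}\binom m\mu$ are linearly independent over the field $\bF_p(y)$. By Cramer's rule, there is $\Pi\in\bZ[y]$, nonzero modulo $p$ and \emph{independent of $k$}, such that $\Pi c_{00}=0$ in $\wt\cA/\cI$. So the ideal $\mathfrak c\subset\wt\cA$ generated by a lift satisfies $\Pi^{2n}\mathfrak c^{2n}=0$. Choose $k$ as in Corollary \ref{torsion} for $\Pi^{2n}$. Then $\mathfrak c^{4n}$ acts by zero on $H'^j$.
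\end{proof}

\subsection{From identities to strings}
Let $L$ be an algebraically closed field over $\bZ_p$. Let $V$ be an $n$-dimensional semisimple $L[\Gamma]$-module, and $W$ a simple $L[\Gamma]$-module, possibly of infinite dimension. We evaluate elements of $\sA$ using the determinant of $V$.

\begin{prop}\label{strings}
Suppose that every identity, evaluated at elements of $\Gamma$ of the correct weights, annihilates $W$. Then $V$ contains $\bigoplus_{k=0}^{s-1}Y\otimes\kappa^k$ for some irreducible $Y$. If $W$ is finite-dimensional, we can take $Y=W$.
\end{prop}

\begin{proof}
For $c\in C$, let $\cE_c\subset\End(V\oplus W)$ be the span of the elements of weight $c$. Call a monoid $\cM=\coprod\cM_c\subset\coprod\cE_c$ \emph{admissible} if it contains the image of $\Gamma$, and if the hypothesis holds for $\cM$ in place of $\Gamma$. By Zorn's lemma, there is a maximal admissible monoid $\cM$. The relations \eqref{basic} are identities. So each $g\in\cM_c$ satisfies $P_g(g)^n=0$, and
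\begin{equation}\label{eigen}
\prod_{k=0}^{s-1}(X-c^k\alpha)\ \text{ divides }\ P_g\qquad\text{for every eigenvalue $\alpha$ of $g$ on $W$.}
\end{equation}

\emph{Step 1: projectors.} Let $g\in\cM_1$, and let $e_{g,\alpha}$ be the projector of $V\oplus W$ onto one of its generalized eigenspaces. We claim that $e_{g,\alpha}\in\cM_1$, and may assume that $e_{g,\alpha}\neq1$. Factor $P_g=AB$, where $B$ is a power of $X-\alpha$ and $A(\alpha)\neq0$. This gives a map $\cH'\to L$ for $a=\deg A$, under which $1-e(g)=e_{g,\alpha}$.

Let $f$ be an identity and $g_i\in\cM$. By Proposition \ref{substitute}, the products $f^\flat\mathsf y_1f^\flat\mathsf y_2\cdots f^\flat$ of some fixed length lie in $\sN\otimes_\cH\cH'$, for new variables $\mathsf y_i$ of any weights. So $f(e_{g,\alpha},g_1,\dots)$ generates a nilpotent ideal in the image of $L[\Gamma]$ in $\End W$. As $W$ is simple, it annihilates $W$. Identities are stable under substituting monomials, so the monoid generated by $\cM$ and $e_{g,\alpha}$ is admissible. The claim follows by maximality.

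\emph{Step 2: a minimal idempotent.} Choose an idempotent $E\in\cM_1$ with $EW\neq0$ and $\dim EV$ minimal. By \eqref{eigen}, $EV\neq0$. Let $g\in E\cM_1E$, and let $\alpha$ be an eigenvalue of $g$ on $EW$. The idempotent $Ee_{g,\alpha}\in\cM_1$ is nonzero on $W$, so it equals $E$ on $V$. Hence \emph{$g$ has a single eigenvalue on $EV\oplus EW$}.

Put $U=V\oplus W$ if $W$ is finite-dimensional, and $U=V$ otherwise. Let $\ov\cE_c$ be the image of $\cE_c$ in $\End U$. The external direct sum $\ov\cE=\bigoplus_c\ov\cE_c$ is a graded quotient of $L[\Gamma]$. By Clifford's theorem, $\ov\cE_1$ is semisimple. So is $E\ov\cE_1E$, which is spanned by $E\cM_1E$.

We claim that $E\ov\cE_1E=LE$. Let $Z$ be a simple module over it. If $g\in E\cM_1E$ is not invertible on $Z$, then $gg'$ is nilpotent on $Z$ for all $g'\in E\cM_1E$. By Burnside's theorem and the trace pairing, $g=0$ on $Z$. The other elements are unipotent in $\PGL(Z)$, so they generate a nilpotent unipotent subgroup by Kolchin's theorem. If this subgroup were nontrivial, the unique eigenspace of a nontrivial central element would be a proper submodule of $Z$. Hence each $g$ acts on every $Z$ by its single eigenvalue, and the claim follows.

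\emph{Step 3: the other weights.} Thus $E$ is a primitive idempotent of $\ov\cE_1$. Let $C'\subset C$ be the stabilizer, under conjugation by $\Gamma$, of the simple factor containing $E$. It has finite index, so $C'/C'^N$ is cyclic for every $N\geq1$. We have $\ov\cE_c=\ov\cE_1\gamma$ for any $\gamma$ of weight $c$. Therefore $E\ov\cE_cE$ is zero for $c\notin C'$. For $c\in C'$, it is a line spanned by some $u_c\in E\cM_cE$, and $u_cu_{c'}\neq0$ in $\ov\cE$.

So $E\ov\cE E$ is a twisted group algebra of $C'$. Taking determinants on $EV$ shows that its commutator pairing is killed by $N=\dim EV$. The pairing thus factors through the cyclic group $C'/C'^N$, and is trivial. Hence $E\ov\cE E$ is commutative. A simple $\ov\cE$-module $Y$ with $EY\neq0$ is determined by the simple $E\ov\cE E$-module $EY$. If $Y$ is finite-dimensional, the latter is a character $\xi_Y$, and
\[
\xi_{Y\otimes\kappa}(u_c)=c\,\xi_Y(u_c).
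\]

\emph{Step 4: the string.} Decompose $V$ into irreducibles, and let $Y_1,Y_2,\dots$ be the summands not killed by $E$. Let $c\in C'$. By Step 2, $u_cu_{c^{-1}}$ is invertible on $EW$, so $u_c$ has a nonzero eigenvalue on $W$. By \eqref{eigen}, there are distinct indices $i_0,\dots,i_{s-1}$ such that
\[
\xi_{Y_{i_k}}(u_c)=c^k\xi_{Y_{i_0}}(u_c)\qquad(0\leq k<s),
\]
and moreover $\xi_{Y_{i_0}}(u_c)=\xi_W(u_c)$ if $W$ is finite-dimensional. For fixed indices, these conditions on $c$ define a subgroup of $C'$. So $C'$ is a finite union of such subgroups. By B.~H.~Neumann's lemma, those of finite index already cover $C'$. They all contain some $C'^N$, and $C'/C'^N$ is cyclic, so one of them equals $C'$. For the corresponding indices, $Y_{i_k}\cong Y_{i_0}\otimes\kappa^k$, and $Y_{i_0}\cong W$ if $W$ is finite-dimensional.
\end{proof}

\subsection{End of the proofs}
Let $R_n$ be the $\bZ_p$-algebra representing the $n$-dimensional determinants of the abstract group $\Gamma$.

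\begin{proof}[Proof of Theorem \ref{uniform}]
Let $\mathcal R\subset\mathcal B$ be the images of $R_n$ and $R_n[\Gamma]$ in $\prod_x\ov\cA(x)$, where $x$ runs over all triples. Let $\mathfrak q$ be a minimal prime of $\mathcal R$, let $L$ be an algebraic closure of its residue field, and let $V$ be the corresponding semisimple representation. The algebra $\mathcal B_{\mathfrak q}$ is nonzero, and the elements of $\mathfrak q$ are central and nilpotent in it. So $\mathcal B\otimes_{\mathcal R}L\neq0$. Any simple module $W$ over this algebra satisfies the hypothesis of Proposition \ref{strings}. Hence $s(V)\geq s$, and $f\in\mathfrak q$.

Thus $f^N=0$ in $\mathcal R$ for some $N$. Since $I(x)^{2n}=0$, the power $f^{2nN}$ annihilates every $H^j(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $1\leq m\leq n/s$, the construction $(\sigma,\rho')\mapsto\sigma\oplus\dots\oplus\sigma(1-s)\oplus\rho'$ defines a map $R_n\to R_m\otimes R_{n-ms}$. It is integral, because the coefficients of a monic factor of a monic polynomial are integral over those of the polynomial. So the locus $s(\rho)\geq s$ is closed in $\Spec R_n$. If $s(\rho_\fp)\leq|j-d|$, there is therefore an $f$ as in Theorem \ref{uniform} with $f(\rho_\fp)\neq0$. A power of a lift of $f$ to $\bT$ kills every $H^j(X_K,M)$. Take the product over $j$.

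It remains to check that $s(\rho)=1$ if $\rho$ is irreducible on $\Gamma_F$. This is clear if $\rho|_\Gamma$ is irreducible. Otherwise $p=2$, and $\rho|_\Gamma=\sigma\oplus\sigma'$ with $\sigma,\sigma'$ irreducible, conjugate and not isomorphic. Suppose that $\sigma'\cong\sigma(-1)$. In characteristic $2$ this says $\sigma'\cong\sigma$. In characteristic $0$ it gives $\sigma\cong\sigma(-2)$, which is impossible by taking determinants.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exponent}]
As above, choose $f$ with $f(\rho)\neq0$, and let $N$ be as in Theorem \ref{uniform}. Let $\varpi$ be a uniformizer of $\cO$. An eigenclass with annihilator $(\varpi^m)$ gives a map $\bT(x)\to\cO/\varpi^m$, for $S$ large. The ideal $I(x)$ maps to zero modulo $\varpi^{\lceil m/2n\rceil}$, and there the determinant is that of $\rho$. Hence $m\leq2nN\operatorname{val}_\varpi f(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{galois}]
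Evaluate an identity at elements of $\Gamma$, and lift its coefficients to $\bT$. In the image of $\bT[\Gamma]$ in $\prod_M\cA(K,S,M)$, the result lies in a nilpotent ideal. This image acts on the simple module $W$, so the result annihilates $W$. Apply Proposition \ref{strings} with $V=\rho_\fp|_\Gamma$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

The case $s=n$ is given by $H^0$, so assume $m\coloneqq n-s\geq1$. Take $F^+$ of even degree, two primes $\ell\neq\ell'$ that split completely in $F$, and places $v\mid\ell$ and $w\mid\ell'$. By \cite[I.7]{HT}, there is a datum whose division algebra has invariants $\pm1/n$ at $v,v^c$ and is split elsewhere. We find classes by $\ell$-adic uniformization, which Thorne \cite{Th2} uses in the opposite direction to raise levels.

\subsection{Uniformization}
Let $K_\ell$ be maximal. By \cite[Theorem 6.50]{RZ}, at one of the two places, say $v$, the variety $X_K$ is uniformized by Drinfeld's space $\Omega$ of dimension $d$, compatibly with the Hecke operators away from $\ell$. The uniformizing group is the similitude group of a totally definite hermitian space of dimension $n$. Let $\sU$ be the unitary group of this space. Let $\cS$ be the space of locally constant $\ov\bF_p$-valued functions on $\sU(\bQ)\backslash\sU(\bA_f)$ that are invariant under the level away from $v$. Write $\Sp_k$ for the generalized Steinberg representation of $\GL_n(F_v)$ of type $(n-k,1,\dots,1)$. We assume that $p>n$ and that the order of $\ell$ modulo $p$ exceeds $n$. Then $\Sp_k$ is irreducible over $\ov\bF_p$.

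\begin{lem}\label{edge}
If an unramified twist of $\Sp_k$ embeds in $\cS[\fm]$, then $H^k(X_K,\ov\bF_p)_\fm\neq0$.
\end{lem}

\begin{proof}
Let $G^0\subset\GL_n(F_v)$ consist of the elements with unit determinant. The unitary group gives a union of components $\coprod_i\Gamma_i\backslash\Omega$ of $X_K$ that is stable under our Hecke operators. Here the $\Gamma_i\subset G^0$ are discrete and cocompact, and $\cS=\bigoplus_iC^\infty(\Gamma_i\backslash G^0)$. By \cite[\S\S3--5]{SS}, one has $H^k(\Omega)=\Sp_k^*(-k)$, and there is a spectral sequence
\[
H^b(\Gamma_i,H^k(\Omega))\Longrightarrow H^{b+k}(\Gamma_i\backslash\Omega).
\]
It degenerates, since Frobenius acts on its rows by distinct scalars. So $\Hom_{G^0}(\Sp_k,\cS)=\bigoplus_iH^0(\Gamma_i,\Sp_k^*)$ is a Hecke quotient of $H^k(X_K,\ov\bF_p)$.
\end{proof}

\subsection{Theta lifts}
Fix an irreducible ramified representation $r$ of $W_{F_w}$, of dimension $m$ and with finite image. Write $\St_m(\beta)$ for the Steinberg representation twisted by $\beta^{\operatorname{val}\det}$, and $\times$ for normalized induction.

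\begin{lem}\label{theta}
There is an algebraic number $\beta_0$ with $|\beta_0|=1$ such that, for infinitely many roots of unity $\zeta$, the group $\sU$ has an automorphic representation $\pi$ with the following properties.
\begin{enumerate}
\item It is trivial at infinity, and unramified at $\ell$ away from $v$.
\item The component $\pi_v$ is an unramified twist of $1_{\GL_s}\times\St_m(\beta_0\zeta)$.
\item For $p\neq\ell,\ell'$, its $p$-adic Galois representations are $\chi\oplus\dots\oplus\chi(1-s)\oplus\rho'$, where $\chi$ is a character unramified at $w$, and $\rho'|_{W_{F_w}}$ is an unramified twist of $r$.
\end{enumerate}
\end{lem}

\begin{proof}
We adapt the argument of Burger and Sarnak \cite{BS}. Let $\sU'$ be a totally definite unitary group in $m$ variables, quasi-split at the finite places. Let $\omega$ be the Weil representation of the dual pair $\sU\times\sU'$, with splitting characters unramified at $\ell\ell'$. Let $\mathbb W$ be the underlying symplectic space over $\bQ$, and $\Theta$ the theta distribution.

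Put $\Sigma=\{\infty,\ell,\ell'\}$. For a small lattice $\mathcal L\subset\mathbb W(\bA^\Sigma)$, let $f_1,\dots,f_N$ be an orthonormal basis of the $\mathcal L$-fixed vectors in $\omega^\Sigma$, for the Heisenberg action. For Schwartz vectors $\varphi,\varphi'\in\omega_\Sigma$, Poisson summation gives
\[
\frac1N\sum_i\Theta(\varphi\otimes f_i)\ov{\Theta(\varphi'\otimes f_i)}=\sum_{z\in\mathbb W(\bQ)\cap\mathcal L}\langle\omega_\Sigma(z)\varphi,\varphi'\rangle.
\]
As $\mathcal L$ shrinks, this tends to $\langle\varphi,\varphi'\rangle$, uniformly under translation by a compact subset of $(\sU\times\sU')(\bA)$. Integrate over the compact automorphic quotient. We find that each matrix coefficient $\langle\omega_\Sigma(g)\varphi,\varphi\rangle$ is a limit of averages of the matrix coefficients of the theta functions of $\varphi\otimes f_i$.

Take $\varphi$ Gaussian at infinity, arbitrary at $v$, and spherical at the other places above $\ell$. At $w$, take it in the supercuspidal Bernstein component of $\GL_m(F_w)$ determined by $r$. Consider the representations $\pi\otimes\pi'$ generated by the resulting theta functions. Their components at infinity are a fixed character. Each $\pi'$ has a cuspidal base change \cite[Corollaire 5.3]{La}, so $\pi'_v$ is tempered \cite[VII.1.11]{HT}. By the above, the $\pi'_v$ weakly contain $\omega_v=L^2(M_{n\times m}(F_v))$, which is a multiple of the regular representation of $\GL_m(F_v)$. So they are dense in the tempered dual. The $\St_m(\beta)$ with $|\beta|=1$ form an open circle there, and hence infinitely many of them occur. The central characters of the $\pi'$ are algebraic of a fixed infinity type. So these numbers $\beta$ are algebraic, and differ by roots of unity.

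At each split place, $\pi$ is $1_{\GL_s}\times\pi'^\vee$, up to twisting the factors by the splitting characters \cite[Th\'eor\`eme 1]{Mi}. Twist $\pi$ by a fixed automorphic character, unramified at $\ell\ell'$, to make it trivial at infinity. Then (1) and (2) hold. Property (3) follows from local-global compatibility for $\pi'$ \cite[VII.1.9]{HT}.
\end{proof}

\subsection{The congruence}
The unnormalized induction of $1_{\GL_s}\otimes\St_m$ is an extension of $\Sp_m$ by $\Sp_{m-1}$. For a suitable sign, it is an unramified twist of $1_{\GL_s}\times\St_m(\ell^{\pm n/2})$. The number $\alpha=\ell^{\pm n/2}/\beta_0$ is not a root of unity. By \cite[Theorem 0.1]{BIR}, given a finite set of primes, only finitely many roots of unity are incongruent to $\alpha$ at all places of $\ov\bQ$ outside that set. So there are arbitrarily large primes $p$ for which some $\zeta$ in Lemma \ref{theta} satisfies $\beta_0\zeta\equiv\ell^{\pm n/2}$ at a place above $p$.

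Take such $p$ and $\pi$. Let $K$ be small enough away from $\ell$, and let $\fm$ be the reduction of the eigensystem of $\pi$. For large $p$, the reduction of $\rho'$ is irreducible and ramified at $w$. So the reduction $\rho_\fm$ of the Galois representation of $\pi$ has $s(\rho_\fm)=s$.

The integral forms in the $\pi$-isotypic space reduce to a nonzero subrepresentation of $\cS[\fm]$. By the Brauer--Nesbitt principle, it has finite length, and its constituents are unramified twists of $\Sp_m$ and $\Sp_{m-1}$. One of these two therefore embeds in $\cS[\fm]$. By Lemma \ref{edge}, $\fm$ occurs in degree $m$ or $m-1$. Theorem \ref{main} excludes the degree $m-1=d-s$. Hence $H^{n-s}(X_K,\ov\bF_p)_\fm\neq0$. \qed

\end{document}
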